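\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\aCH}{\widehat{\operatorname{CH}}}
\newcommand{\adeg}{\widehat{\deg}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Height}{\operatorname{Height}}

\title[Hodge index inequality in codimension two]
{Hodge index inequality in codimension two for abelian varieties with complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

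Let $A$ be an abelian variety of dimension $g\ge 3$ over a number field $K$, $L$ an ample line bundle on $A$, and $\langle\ ,\ \rangle$ the Beilinson--Bloch height pairing of homologically trivial cycles. Suppose that $A$ has complex multiplication. The aim of this paper is to prove the inequality
$$
\langle z, L^{g-3}\cdot z\rangle\ \ge\ 0
$$
for every homologically trivial $z\in\CH^2(A)_\QQ$ with $L^{g-2}\cdot z=0$ (cf.\ Theorem~\ref{hodge}). This is the sign predicted in codimension two by Beilinson's Hodge index conjecture \cite{Be}, which is a part of the arithmetic standard conjectures of Gillet and Soul\'e \cite{GS2}. If $g\le 4$, the predicted sign follows in every codimension. As an application, the Gross--Schoen cycle of a curve $X$ of genus $g\ge2$ whose Jacobian has complex multiplication has non-negative height. Equivalently, $X$ satisfies the inequality
$$
\omega_a^2\ \ge\ \frac{2g-2}{2g+1}\,\varphi(X)
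$$
conjectured by S.~Zhang \cite{Zh2} (cf.\ Corollary~\ref{curve}). For such curves, this is the sharp form, with the admissible metric, of the inequalities of Bost \cite{Bo} and Moriwaki \cite{Mo1} between the self-intersection of the dualizing sheaf and the Faltings height. We prove semi-definiteness only. The strict inequality, and the case without complex multiplication, are not settled here.

In codimension one the Hodge index theorem is due to N\'eron and Tate, Faltings \cite{Fa}, Hriljac \cite{Hr} and Moriwaki \cite{Mo2}. In higher codimension, K\"unnemann \cite{Ku1} treated projective spaces, among other things, and Zhang \cite{Zh3} proved the analogue in codimension two over function fields of characteristic zero. The geometric Hodge standard conjecture in positive characteristic was proved for abelian fourfolds by Ancona \cite{An}, and has been announced for all abelian varieties in \cite{OA}; these results do not concern heights over number fields, and we do not use them. For curves over number fields, Zhang's inequality is an equality in the hyperelliptic case \cite{Zh2}, and Wilms \cite{Wi} proved it in general with half the constant. Gao and Zhang \cite{GZ} bounded the Gross--Schoen height below by a positive multiple of the Faltings height minus a constant, on a dense open subset of the moduli space. To our knowledge, the inequality in codimension two was not known, for all cycles, on any variety over a number field with $h^{3,0}\ne0$. On $A$ there can be cycles which are homologically but not algebraically trivial, as on the Jacobian of the Fermat quartic \cite{Bl2}.

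The proof evaluates a product of $m+1$ nef classes on the power $C^m\subset A^m$ of a curve $C$. Nef classes on powers of a curve were used by de Jong \cite{dJ} and Wilms \cite{Wi}, and positive classes on powers of a CM elliptic curve were studied in \cite{DELV}. After averaging, our intersection number consists of error terms, one for each factor of $C^m$, and multiples of the height we want, one for each pair of factors. Complex multiplication lets us choose the nef classes so that the coefficients are products of three complex Vandermonde determinants. Then all pairs contribute with the same sign, and they outweigh the error terms by a factor of order $m^{1/4}$. This choice was suggested by the Kalmeyer--Laughlin wave function \cite{KL} and by the triple orthogonality of Reed--Solomon codes (see \cite{KT}); no result from those subjects is needed.

In \S1, we prove an integral inequality for Vandermonde determinants. In \S2, we use it to determine the sign of a height attached to an arbitrary one-cycle. The applications to the height pairing and to the dualizing sheaf are given in \S3.

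\section{Averages of products of three Vandermonde determinants}

Let $\Sigma$ be the unit sphere of $\CC^2$ with its invariant probability measure. For $s=(\alpha,\beta)$ and $s'=(\alpha',\beta')$, we put $[s,s']=\alpha\beta'-\beta\alpha'$. For $s_\mu=(\alpha_\mu,\beta_\mu)$, we put
$$
D(s_0,\dots,s_k)=\det\bigl(\alpha_\mu^{k-\nu}\beta_\mu^{\nu}\bigr)_{0\le\mu,\nu\le k}
=\prod_{\mu<\nu}[s_\mu,s_\nu].
$$
Fix $n\ge1$ and set $m=3n+2$. For $t=(t_1,\dots,t_m)\in\Sigma^m$ and an ordered subset $I$ of $\{1,\dots,m\}$, we write $D_I=D((t_i)_{i\in I})$. Its absolute value does not depend on the order. We define
\begin{align*}
U(t)&=\sum_{(i,j,T_1,T_2,T_3)}\ \prod_{a=1}^3\Bigl(|D_{T_a}|^2\prod_{l\in T_a}\bigl|[t_l,t_i]\,[t_l,t_j]\bigr|\Bigr),\\
W(t)&=\sum_{(i,T_1,T_2,T_3)}|D_{T_1\cup\{i\}}|^2\,|D_{T_2\cup\{i\}}|^2\,|D_{T_3}|^2 .
\end{align*}
The first sum runs over the ordered partitions of $\{1,\dots,m\}$ into $\{i\},\{j\},T_1,T_2,T_3$ with $\#T_1=\#T_2=\#T_3=n$. The second runs over the ordered partitions into $\{i\},T_1,T_2,T_3$ with $\#T_1=\#T_2=n$ and $\#T_3=n+1$. The result of this section is the following.

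\begin{theorem}\label{vander}
$\displaystyle \int_{\Sigma^m}U\ \ge\ (n+1)^{1/4}\int_{\Sigma^m}W\ >\ 0$.
\end{theorem}

\begin{proof}
We begin with a computation of a type familiar from random matrices (cf.\ \cite{Ko}).

\begin{lemma}\label{beta}
For $\gamma\ge0$ and $s\in\Sigma$, the integral
$$
G(\gamma)=\int_{\Sigma^n}|D(s_1,\dots,s_n)|^2\prod_{l=1}^n|[s_l,s]|^\gamma\,ds_1\cdots ds_n
$$
is independent of $s$, and $G(1)^2\ge(n+1)^{-1/4}\,G(0)\,G(2)$.
\end{lemma}

\begin{proof}
The group $SU(2)$ acts transitively on $\Sigma$ and preserves $[\ ,\ ]$. So we may take $s=(1,0)$, and then $|[s_l,s]|=|\beta_l|$. The monomials $\alpha^{n-j}\beta^{j-1}$ $(1\le j\le n)$ are orthogonal for the weight $|\beta|^\gamma$, and $|\beta|^2$ is uniformly distributed on $[0,1]$. Expanding the determinant, we get
$$
G(\gamma)=n!\prod_{j=1}^n\int_0^1x^{j-1+\gamma/2}(1-x)^{n-j}dx
=n!\prod_{j=1}^n\frac{\Gamma(j+\gamma/2)\,\Gamma(n+1-j)}{\Gamma(n+1+\gamma/2)}.
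$$
Put $\phi(y)=\Gamma(y+\frac12)^2/(\Gamma(y)\Gamma(y+1))$. Then
$$
\frac{\phi(y+1)}{\phi(y)}=1+\frac1{4y(y+1)}\le\exp\Bigl(\frac1{4y}-\frac1{4(y+1)}\Bigr).
$$
It follows that
\begin{align*}
\frac{G(1)^2}{G(0)G(2)}=\prod_{j=1}^n\frac{\phi(j)}{\phi(n+1)}
&\ge\exp\Bigl(-\frac14\sum_{j=1}^n\Bigl(\frac1j-\frac1{n+1}\Bigr)\Bigr)\\
&=\exp\Bigl(-\frac14\sum_{j=2}^{n+1}\frac1j\Bigr)\ge(n+1)^{-1/4}.\qedhere
\end{align*}
\end{proof}

We return to Theorem~\ref{vander}. In a term of $W$, fix $t_i$ and integrate over the other variables. Each of the three factors gives $G(2)$. Hence
\begin{equation}\label{intW}
\int W=\frac{m!}{(n!)^3\,(n+1)}\,G(2)^3>0.
\end{equation}
In the same way,
$$
\int U=\frac{m!}{(n!)^3}\iint\Phi(s,s')^3\,ds\,ds',
$$
where
$$
\Phi(s,s')=\int_{\Sigma^n}|D(s_1,\dots,s_n)|^2\prod_{l=1}^n\bigl|[s_l,s][s_l,s']\bigr|\ \ge0.
$$
Put $Y(s_1,\dots,s_n)=\int_\Sigma\prod_l|[s_l,s]|\,ds$. By the Cauchy--Schwarz inequality,
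$$
\iint\Phi=\int|D|^2\,Y^2\ \ge\ \frac{\bigl(\int|D|^2\,Y\bigr)^2}{\int|D|^2}=\frac{G(1)^2}{G(0)}.
$$
Jensen's inequality gives $\iint\Phi^3\ge(\iint\Phi)^3$. Therefore, by \eqref{intW} and Lemma~\ref{beta},
$$
\frac{\int U}{\int W}\ \ge\ (n+1)\Bigl(\frac{G(1)^2}{G(0)G(2)}\Bigr)^3\ \ge\ (n+1)^{1/4}.\qedhere
$$
\end{proof}

\section{Inequality for the height of a one-cycle}

Let $K$ be a number field and $O_K$ its ring of integers. Let $B$ be an abelian variety over $K$ which extends to an abelian scheme $\mathcal B$ over $O_K$. We denote by $\Pic^+(B)$ the finite-dimensional space of symmetric classes in $\Pic(B)\otimes\QQ$. Each $M\in\Pic^+(B)$ extends uniquely to a class $\widehat M\in\aCH{}^1(\mathcal B)_\QQ$ which is trivial along the zero section and has translation invariant curvature. This extension is linear, and commutes with pull-back by homomorphisms.

Let $R(B)$ be the symmetric algebra of $\Pic^+(B)\otimes\CC$. Let $V$ be a $d$-dimensional cycle on $B$ with rational coefficients, and $\mathcal V$ its closure in $\mathcal B$. Using the intersection theory of \cite{GS1} and \cite[\S2.3]{BGS}, we put
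$$
h(M_0\cdots M_d\mid V)=\adeg\bigl(\widehat M_0\cdots\widehat M_d\mid\mathcal V\bigr),\qquad
\deg(M_1\cdots M_d\mid V)=(M_1\cdots M_d\cdot V).
$$
We extend $h(\,\cdot\mid V)$ and $\deg(\,\cdot\mid V)$ to $\CC$-linear forms on $R(B)$, vanishing in all other degrees. We need three standard properties.

\begin{enumerate}
\item[(H1)] For a homomorphism $u$, we have $h(u^*P\mid V)=h(P\mid u_*V)$.
\item[(H2)] For $P\in R(B)$ and $P'\in R(B')$, pulled back to $B\times B'$, we have
$$
h(PP'\mid V\times V')=h(P\mid V)\deg(P'\mid V')+\deg(P\mid V)\,h(P'\mid V').
$$
\item[(H3)] If $V$ is effective and $M_0,\dots,M_d\in\Pic^+(B)\otimes\RR$ are nef, then $h(M_0\cdots M_d\mid V)\ge0$.
\end{enumerate}

The first two follow from the projection formula \cite[\S2.3]{BGS}. For (H3), we may assume by continuity that the $M_i$ are ample and rational. Then $\widehat M_i$ is relatively ample, has positive curvature, and defines the N\'eron--Tate height, which is non-negative. So it is a nef Hermitian $\QQ$-line bundle, and intersection numbers of such bundles are non-negative \cite[Proposition~2.3]{Mo3}.

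An abelian variety $A$ over $K$ has \emph{complex multiplication} if $A_{\overline K}$ is isogenous to a product of simple abelian varieties $A_i$ such that $\End(A_i)\otimes\QQ$ is a field of degree $2\dim A_i$. It then has good reduction everywhere over a finite extension of $K$ \cite{ST}. For $L\in\Pic^+(A)$, we put
$$
Q=(p_1+p_2)^*L-p_1^*L-p_2^*L\in\Pic^+(A^2),
$$
where $p_i$ always denotes the $i$-th projection of a power of $A$. This section is devoted to the following theorem. It proves Conjecture~1.1 of \cite{Gu} for one-cycles on abelian varieties with complex multiplication.

\begin{theorem}\label{main}
Let $A$ be an abelian variety over $K$ with complex multiplication and with good reduction everywhere, and let $L\in\Pic^+(A)$ be ample. Then
$$
h(Q^3\mid Z\times Z)\le0
$$
for every one-cycle $Z$ on $A$ with rational coefficients.
\end{theorem}

\begin{proof}
A finite extension of $K$ multiplies $h$ by its degree. By (H1), we may also pull back $L$ and $Z$ by an isogeny. Hence, by Poincar\'e's reducibility theorem, we may assume that $A=\prod A_i$ with $A_i$ geometrically simple, that $L$ is a sum of ample classes on the factors, and that all endomorphisms are defined over $K$.

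Put $g=\dim A$ and $E=\prod_i\End(A_i)\otimes\QQ$. This is a product of CM fields, on which the Rosati involution of $L$ is complex conjugation. We choose an isomorphism of $\RR$-algebras
$$
E\otimes\RR\simeq\CC^g,\qquad x\mapsto(x_1,\dots,x_g),
$$
and denote by $e_1,\dots,e_g$ the minimal idempotents. Let $\iota_a\in E\otimes\RR$ be the element with $a$-th coordinate $\sqrt{-1}$ and other coordinates $0$.

For $u,v\in\Hom(B,A)$, put $Q(u,v)=(u,v)^*Q$. This is symmetric and bilinear, and we extend it to $\Hom(B,A)\otimes\RR$. We have $Q(u,u)=2u^*L$ and $Q(xu,v)=Q(u,\bar xv)$ for $x\in E\otimes\RR$. Define
$$
\theta_a(u,v)=\tfrac12\bigl(Q(e_au,v)-\sqrt{-1}\,Q(\iota_au,v)\bigr)\in\Pic^+(B)\otimes\CC .
$$
These classes satisfy
\begin{equation}\label{herm}
\begin{gathered}
\theta_a(xu,yv)=x_a\bar y_a\,\theta_a(u,v),\qquad \theta_a(v,u)=\overline{\theta_a(u,v)},\\
Q(u,v)=\sum_{a=1}^g\bigl(\theta_a(u,v)+\theta_a(v,u)\bigr).
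\end{gathered}
\end{equation}
The class $\theta_a(u,u)=\frac12Q(e_au,e_au)$ is real. It is nef, being a limit of classes $w^*L$ with $w\in\Hom(B,A)\otimes\QQ$. If we replace the $a$-th coordinate of $E\otimes\RR$ by its conjugate, then $\theta_a(u,v)$ and $\theta_a(v,u)$ are interchanged. We write
$$
\theta_a=\theta_a(1,1)\ \text{ on } A,\qquad \theta^a_{ij}=\theta_a(p_i,p_j)\ \text{ on } A^m .
$$
Thus $\theta^a_{ii}=p_i^*\theta_a$. The nef class $\theta_a$ is non-zero, because the Rosati involution is positive. Hence $(\theta_a\cdot L^{g-1})>0$.

The class $Q^3$ changes sign under $[-1]\times1$ and under $1\times[-1]$. By (H1), the number $h(Q^3\mid Z\times Z)$ is therefore unchanged when we add to $Z$ a cycle of the form $Z'+[-1]_*Z'$. Take for $Z'$ the negative part of $Z$ plus a complete intersection curve of class proportional to $L^{g-1}$. In this way we may assume that $Z=C$ is effective and that
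$$
d_a=\deg(\theta_a\mid C)>0\qquad(1\le a\le g).
$$

Three lemmas are needed. The first is the simplest case of our method.

\begin{lemma}\label{easy}
For every $a$, we have $h(\theta^a_{11}\theta^a_{22}\,Q\mid C\times C)\ge0$.
\end{lemma}

\begin{proof}
On $A^m$, we have $(p_1+\dots+p_m)^*L=\sum_ip_i^*L+\sum_{i<j}Q(p_i,p_j)$. By (H3) and (H2),
\begin{align*}
0&\le h\bigl(\theta^a_{11}\cdots\theta^a_{mm}\cdot(p_1+\dots+p_m)^*L\mid C^m\bigr)\\
&=m\,d_a^{m-1}\,h(\theta_aL\mid C)+\binom m2d_a^{m-2}\,h(\theta^a_{11}\theta^a_{22}\,Q\mid C\times C).
\end{align*}
Divide by $\binom m2d_a^{m-2}$ and let $m\to\infty$.
\end{proof}

For $P\in R(B)$, we write $P\equiv0$ if $h(PP'\mid V)=0$ for all $P'\in R(B)$ and all cycles $V$ on $B$. Such elements form an ideal.

\begin{lemma}\label{plucker}
In $R(A^m)$, we have $\theta^a_{ij}\theta^a_{kl}\equiv-\theta^a_{il}\theta^a_{kj}$ for all $a,i,j,k,l$.
\end{lemma}

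\begin{proof}
We first show that the class $\kappa=\theta_a^2$ vanishes in $\CH^2(A)\otimes\RR$. Since $L$ is symmetric, $L^g$ is a non-zero multiple of the origin in $\CH^g(A)_\QQ$ \cite{Bv1}. So the graph of $x\in E\cap\End(A)$ is a fixed rational multiple of $((p_2-xp_1)^*L)^g$. It follows that $x\mapsto x_*\kappa$ is a polynomial map with values in a finite-dimensional real vector space.

If $x$ is an isogeny, then $x^*\kappa=|x_a|^4\kappa$ and $x_*x^*\kappa=\deg(x)\,\kappa=\prod_b|x_b|^2\,\kappa$. Hence
$$
|x_a|^2\,x_*\kappa=\prod_{b\ne a}|x_b|^2\ \kappa .
$$
The isogenies are Zariski dense in $E\otimes\RR$, so this is an identity of polynomials. Its value at $x=1-e_a$ shows that $\kappa=0$.

Consequently, $\theta_a^2\in R(A)$ is a real linear combination of elements $\rho\in\operatorname{Sym}^2\Pic^+(A)$ which vanish in $\CH^2(A)_\QQ$. We claim that $u^*\rho\equiv0$ for such a $\rho$ and every homomorphism $u:B\to A$. Let $\mathcal A$ be the abelian scheme extending $A$, and let $\widehat\rho\in\aCH{}^2(\mathcal A)_\QQ$ be the class defined by $\rho$. Its curvature is translation invariant and exact, hence zero. Its restriction to the generic fiber is also zero. Thus $\widehat\rho$ is represented by a pair $(\sum_vY_v,\eta)$. Here the $Y_v$ are $\QQ$-divisors on finitely many closed fibers $\mathcal A_v$, and $\eta$ is a harmonic $(1,1)$-form. Let $V$ be a $d$-cycle on $B$, and $P'$ a product of $d-1$ elements of $\Pic^+(B)$. Then
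$$
h(u^*\rho\cdot P'\mid V)=\sum_v(u^*Y_v\cdot P'\cdot\mathcal V_v)\log N(v)+\frac12\int_{V(\CC)}u^*\eta\wedge c_1(P'),
$$
where $N(v)$ is the order of the residue field, and $c_1(P')$ is the product of the curvature forms. When $u$ is replaced by $2u$, the left side is multiplied by $16$ and the right side by $4$. So both vanish, which proves the claim.

We have shown that $\theta_a(u,u)^2\equiv0$ for $u\in\Hom(A^m,A)$. This is a polynomial identity in $u$, so it holds on $\Hom(A^m,A)\otimes\RR$. Take $u=\sum_i\xi_ip_i$ with $\xi_i\in e_a(E\otimes\RR)=\CC$. By \eqref{herm}, we get
$$
\sum_{i,j,k,l}\xi_i\bar\xi_j\xi_k\bar\xi_l\ \theta^a_{ij}\theta^a_{kl}\equiv0 .
$$
The coefficient of $\xi_i\xi_k\bar\xi_j\bar\xi_l$ is a positive multiple of $\theta^a_{ij}\theta^a_{kl}+\theta^a_{il}\theta^a_{kj}$.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{key}
If $a,b,c$ are distinct, then $h(\theta^a_{12}\theta^b_{12}\theta^c_{12}\mid C\times C)$ is real and non-positive.
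\end{lemma}

\begin{proof}
We may assume that $(a,b,c)=(1,2,3)$. Put
\begin{gather*}
H=-h(\theta^1_{12}\theta^2_{12}\theta^3_{12}\mid C\times C),\\
\Xi=h(\theta_1\theta_2\mid C)\,d_3+h(\theta_1\theta_3\mid C)\,d_2+h(\theta_2\theta_3\mid C)\,d_1\ge0 .
\end{gather*}
By \eqref{herm}, complex conjugation has the same effect on $H$ as exchanging the two factors of $C\times C$. So $H$ is real.

Let $n\ge1$ and $m=3n+2$, as in \S1. Fix $t\in\Sigma^m$, with $t_i=(\alpha_i,\beta_i)$, such that $[t_i,t_j]\ne0$ for $i\ne j$. We shall prove that
\begin{equation}\label{pointwise}
W(t)\,\Xi+\tfrac14\,U(t)\,H\ge0 .
\end{equation}

\emph{A product of nef classes.} Let $\zeta=(\zeta_{ai})$, for $1\le a\le3$ and $1\le i\le m$, be complex numbers of absolute value one. Identifying $\CC$ with $e_a(E\otimes\RR)$, we put
$$
u_{a\nu}=\sum_{i=1}^m\zeta_{ai}\,\alpha_i^{n-\nu}\beta_i^{\nu}\,p_i\in\Hom(A^m,A)\otimes\RR,\qquad
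P_\zeta=\prod_{a=1}^3\prod_{\nu=0}^n\theta_a(u_{a\nu},u_{a\nu}).
$$
This is a product of $3n+3=m+1$ nef classes. By (H3),
\begin{equation}\label{nef}
h(P_\zeta\mid C^m)\ge0 .
\end{equation}
For sequences $I=(i_\nu)$ and $J=(j_\nu)$ of the same length, put $\theta^a_{I,J}=\prod_\nu\theta^a_{i_\nu j_\nu}$. By Lemma~\ref{plucker}, this is alternating in $I$ and in $J$ modulo $\equiv$. Therefore
\begin{equation}\label{expand}
P_\zeta\equiv\sum_{(I_a,J_a)_{a}}\ \prod_{a=1}^3\Bigl(\prod_{i\in I_a}\zeta_{ai}\prod_{j\in J_a}\bar\zeta_{aj}\Bigr)\,D_{I_a}\overline{D_{J_a}}\ \theta^a_{I_a,J_a}.
\end{equation}
Here $I_a$ and $J_a$ run over the subsets of $\{1,\dots,m\}$ with $n+1$ elements. In each term we may order these subsets as we please.

\emph{Averaging over $\zeta$.} Put
$$
w_i=\prod_{l\ne i}[t_l,t_i],\qquad \epsilon_i=\bar w_i/|w_i| .
$$
We integrate \eqref{nef} over the torus of all $\zeta$, with its Haar probability measure, against the non-negative function
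$$
\prod_{i=1}^m\bigl(1+\operatorname{Re}(\bar\epsilon_i\,\zeta_{1i}\zeta_{2i}\zeta_{3i})\bigr).
$$
In a term of \eqref{expand}, the variables with second index $i$ occur through a character $\zeta_{1i}^{k_1}\zeta_{2i}^{k_2}\zeta_{3i}^{k_3}$. Its integral against the $i$-th factor is $1$ for $(k_1,k_2,k_3)=(0,0,0)$. It is $\epsilon_i/2$ for $(1,1,1)$, it is $\bar\epsilon_i/2$ for $(-1,-1,-1)$, and it is $0$ otherwise.

So a term survives only if
$$
I_a=T_a\cup I^+,\qquad J_a=T_a\cup I^-\qquad(a=1,2,3).
$$
Here $I^+$ and $I^-$ do not depend on $a$, have the same cardinality $r$, and are disjoint from each other and from $T_1\cup T_2\cup T_3$. We order $I_a$ as $(T_a,I^+)$ and $J_a$ as $(T_a,I^-)$. The class in this term is then
$$
\prod_{a=1}^3\theta^a_{I^+,I^-}\cdot\prod_{a=1}^3\prod_{l\in T_a}p_l^*\theta_a .
$$
The first product has degree $3r$, and is pulled back from the $2r$ factors indexed by $I^+\cup I^-$. By (H2), the height on $C^m$ vanishes unless $3r\le2r+1$ and every index outside $I^+\cup I^-$ belongs to some $T_a$. Two cases remain.

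\emph{The case $r=0$.} The three sets $T_a$ have $n+1$ elements each and cover $\{1,\dots,m\}$. So exactly one index $i$ belongs to two of them. If these are $T_1$ and $T_2$, then (H2) shows that the term contributes
$$
|D_{T_1}|^2|D_{T_2}|^2|D_{T_3}|^2\cdot h(\theta_1\theta_2\mid C)\,d_1^nd_2^nd_3^{n+1}.
$$
The other two possibilities are similar. The total contribution is $(d_1d_2d_3)^n\,W(t)\,\Xi$.

\emph{The case $r=1$.} Write $I^+=\{i\}$ and $I^-=\{j\}$. The sets $T_a$ have $n$ elements each, and form a partition of the remaining $3n$ indices. By (H2), the height of the class is $-(d_1d_2d_3)^nH$. Since $D_{(T_a,i)}=D_{T_a}\prod_{l\in T_a}[t_l,t_i]$, its coefficient is
$$
\frac{\epsilon_i\bar\epsilon_j}4\ \prod_{a=1}^3|D_{T_a}|^2\prod_{l\ne i,j}[t_l,t_i]\,\overline{[t_l,t_j]} .
$$
The last product does not depend on the partition. As $[t_j,t_i]=-[t_i,t_j]$, we have
$$
\epsilon_i\bar\epsilon_j\prod_{l\ne i,j}[t_l,t_i]\,\overline{[t_l,t_j]}
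=\frac{\epsilon_iw_i\ \overline{\epsilon_jw_j}}{[t_j,t_i]\,\overline{[t_i,t_j]}}
=-\frac{|w_i|\,|w_j|}{|[t_i,t_j]|^2}
=-\prod_{l\ne i,j}\bigl|[t_l,t_i]\,[t_l,t_j]\bigr| .
$$
Thus all these coefficients are negative, and the total contribution is $\frac14(d_1d_2d_3)^n\,U(t)\,H$.

Dividing by $(d_1d_2d_3)^n$, we obtain \eqref{pointwise} for almost all $t$. We integrate it over $\Sigma^m$ and apply Theorem~\ref{vander}. This gives
$$
H\ge-4\,(n+1)^{-1/4}\,\Xi .
$$
Neither $H$ nor $\Xi$ depends on $n$. Hence $H\ge0$.
\end{proof}

We can now finish the proof of Theorem~\ref{main}. By \eqref{herm}, $Q=\sum_aQ_a$ with $Q_a=\theta^a_{12}+\theta^a_{21}$. Lemma~\ref{plucker} gives $Q_a^2\equiv-2\theta^a_{11}\theta^a_{22}$ and $\theta^a_{11}Q_a\equiv0$. Therefore
$$
Q^3\equiv6\sum_{a<b<c}Q_aQ_bQ_c-6\sum_a\theta^a_{11}\theta^a_{22}\,Q .
$$
Each $Q_aQ_bQ_c$ is a sum of eight monomials. Each of them takes the form $\theta^a_{12}\theta^b_{12}\theta^c_{12}$ after we conjugate some of the coordinates of $E\otimes\RR$. The choice of these coordinates was arbitrary, so Lemma~\ref{key} applies to all eight. Together with Lemma~\ref{easy}, this shows that $h(Q^3\mid C\times C)\le0$.
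\end{proof}

\section{Hodge index inequality and self-intersection of the dualizing sheaf}

We recall the height pairing of \cite{Be} and \cite{Bl1} for an abelian variety $A$ of dimension $g$ which extends to an abelian scheme $\mathcal A$ over $O_K$. Let $x\in\CH^p(A)_\QQ$ and $y\in\CH^{g+1-p}(A)_\QQ$ be homologically trivial. Let $\widehat y$ be the closure of a representative of $y$, equipped with a Green current of zero curvature. Let $\widehat x$ be any arithmetic class extending $x$. Then
$$
\langle x,y\rangle=\adeg(\widehat x\cdot\widehat y).
$$
This is independent of the choices, since $\widehat y$ is homologically trivial on every fiber. If $A$ has good reduction only over a finite extension $K'$, one computes over $K'$ and divides by $[K':K]$ (cf.\ \cite{Ku2}).

\begin{theorem}\label{hodge}
Let $A$ be an abelian variety of dimension $g\ge3$ with complex multiplication over a number field $K$, and $L$ an ample line bundle on $A$. If $z\in\CH^2(A)_\QQ$ is homologically trivial and $L^{g-2}\cdot z=0$, then
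$$
\langle z,L^{g-3}\cdot z\rangle\ge0 .
$$
\end{theorem}

\begin{proof}
After an extension of $K$, we may assume that $A$ has good reduction everywhere, and that $L$ is a translate of a symmetric class in $\Pic(A)\otimes\QQ$. Translations preserve the pairing, so we may take $L\in\Pic^+(A)$.

Let $\CH^p_s(A)$ be the subspace of $\CH^p(A)_\QQ$ on which $[k]^*$ acts as $k^{2p-s}$ for all $k$. We use the following results of Beauville; see \cite{Bv1} for (B1), and \cite[\S5]{Bv2} for (B2) and (B3).
\begin{enumerate}
\item[(B1)] $\CH^p(A)_\QQ=\bigoplus_{s\le p}\CH^p_s(A)$.
\item[(B2)] Multiplication by $L^{g-2}$ is injective on $\CH^2_2(A)$.
\item[(B3)] If $y\in\CH^2_1(A)$ and $L^{g-2}y=0$, then
$$
p_{2*}\bigl(Q^3\cdot p_1^*(L^{g-3}y)\bigr)=-6\,(g-3)!\,\chi(L)\,y,\qquad\text{where }\chi(L)=(L^g)/g! .
$$
\end{enumerate}
The formula in (B3) is \cite[Corollary~5.4]{Bv2}, where the Fourier transform has the kernel $\chi(L)^{-1}e^{-Q}$.

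Write $z=\sum_{s\le2}z_s$ as in (B1). Every $z_s$ is homologically trivial and is killed by $L^{g-2}$. By (B2), $z_2=0$. The projection formula gives $\langle[2]^*x,[2]^*y\rangle=2^{2g}\langle x,y\rangle$. Hence $\langle z_s,L^{g-3}z_{s'}\rangle=0$ unless $s+s'=2$. Let $Z$ be a one-cycle representing $L^{g-3}z_1$. By (B3), we get
$$
\langle z,L^{g-3}z\rangle=\langle z_1,Z\rangle
=-\frac{\langle p_{2*}(Q^3\cdot p_1^*Z),\,Z\rangle}{6\,(g-3)!\,\chi(L)} .
$$

It remains to identify the numerator with $h(Q^3\mid Z\times Z)$. This is a case of \cite[Theorem~1.3]{Gu}, and with good reduction it can be seen as follows. Let $\widehat Z=(\mathcal Z,g_Z)$ be the closure of $Z$ with a Green current of zero curvature. The class $p_{2*}(\widehat Q^3\cdot p_1^*\widehat Z)$ extends $p_{2*}(Q^3\cdot p_1^*Z)$. So the numerator is
$$
\adeg\bigl(\widehat Q^3\cdot p_1^*\widehat Z\cdot p_2^*\widehat Z\bigr)
=h(Q^3\mid Z\times Z)+\frac12\int c_1(\widehat Q)^3\wedge p_1^*g_Z\wedge p_2^*\delta_Z .
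$$
Every term of the form $c_1(\widehat Q)^3$ contains three differentials from the second factor, while $Z(\CC)$ has real dimension two. Thus the integral vanishes, and Theorem~\ref{main} completes the proof.
\end{proof}

In codimension one, the expected sign is the positivity of the N\'eron--Tate height. We therefore have the following.

\begin{corollary}
Let $A$ be an abelian variety of dimension $g\le4$ with complex multiplication over a number field, and $L$ an ample line bundle on $A$. Let $1\le p\le(g+1)/2$. Then
$$
(-1)^p\,\langle z,L^{g+1-2p}\cdot z\rangle\ge0
$$
for every homologically trivial $z\in\CH^p(A)_\QQ$ with $L^{g+2-2p}\cdot z=0$.
\end{corollary}

We turn to curves. Let $X$ be a smooth, projective, geometrically connected curve of genus $g\ge2$ over $K$ with semistable reduction, and let $J$ be its Jacobian. Enlarging $K$, we choose a divisor class $\xi$ with $(2g-2)\xi=K_X$, and embed $X$ in $J$ by $x\mapsto x-\xi$. Let $\Delta_\xi$ be the Gross--Schoen cycle on $X^3$ with base $\xi$. Let $\omega_{Ar}^2$ be the self-intersection of the relative dualizing sheaf with the Arakelov metric, and $\omega_a^2$ the admissible self-intersection of \cite{Zh1}. With the local invariants $\varphi_v$, $\varepsilon_v$ and $\varphi(X_\sigma)$ of \cite[\S1]{Zh2}, we have
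\begin{equation}\label{adm}
\omega_a^2=\omega_{Ar}^2-\sum_v\varepsilon_v\log N(v),
\end{equation}
and we put
$$
\varphi(X)=\sum_v\varphi_v\log N(v)+\sum_\sigma\varphi(X_\sigma).
$$
Here $v$ runs over the finite places, and $\sigma$ over the embeddings of $K$ in $\CC$.

We normalize the Faltings height by the inner product $\frac{\sqrt{-1}}2\int\alpha\wedge\bar\beta$ on holomorphic one-forms, as in \cite{Mo1}. Let $\delta_v$ be the number of nodes of the geometric fiber at $v$ of the minimal regular model. Let $\delta(X_\sigma)$ be Faltings' delta invariant minus $4g\log2\pi$. The Noether formula of \cite{Fa} and \cite{MB} then reads
\begin{equation}\label{noether}
12\,[K:\QQ]\,\Height_{Fal}(J)=\omega_{Ar}^2+\sum_v\delta_v\log N(v)+\sum_\sigma\delta(X_\sigma).
\end{equation}

\begin{corollary}\label{curve}
If $J$ has complex multiplication, then $\langle\Delta_\xi,\Delta_\xi\rangle\ge0$, and
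\begin{align*}
\omega_a^2&\ge\frac{2g-2}{2g+1}\,\varphi(X),\\
\frac{\omega_a^2}{[K:\QQ]}&\ge\frac{4(g-1)}g\,\Height_{Fal}(J)+\frac{g-1}{3g\,[K:\QQ]}\sum_\sigma\bigl(2\varphi(X_\sigma)-\delta(X_\sigma)\bigr).
\end{align*}
\end{corollary}

\begin{proof}
Since $J$ is semistable and has potentially good reduction, it has good reduction everywhere. Let $L$ be the symmetric class of the principal polarization. Zhang proved that
$$
\frac{2g+1}{2g-2}\,\omega_a^2-\varphi(X)=\langle\Delta_\xi,\Delta_\xi\rangle=-h(Q^3\mid X\times X)
$$
(\cite[Theorems~1.3.1, 1.5.6 and 2.3.5]{Zh2}; see also \cite[Theorem~1.2]{Gu}). So the first two assertions follow from Theorem~\ref{main}.

All the reduction graphs of $X$ are trees. A node which separates the fiber into parts of genera $i$ and $g-i$ contributes $1$ to $\delta_v$. It contributes $4i(g-i)/g-1$ to $\varepsilon_v$, and $2i(g-i)/g$ to $\varphi_v$ \cite[\S4]{Zh2}. Hence $\delta_v+\varepsilon_v=2\varphi_v$. By \eqref{adm} and \eqref{noether},
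$$
12\,[K:\QQ]\,\Height_{Fal}(J)=\omega_a^2+2\varphi(X)+\sum_\sigma\bigl(\delta(X_\sigma)-2\varphi(X_\sigma)\bigr).
$$
We have just seen that $\omega_a^2+2\varphi(X)\le\frac{3g}{g-1}\,\omega_a^2$. This gives the last assertion.
\end{proof}

The corollary applies, for example, to all Fermat curves of degree at least four. Its inequalities are sharp: they are equalities when $X$ is hyperelliptic \cite[Corollary~1.3.3]{Zh2}.

\begin{remark}
One expects Theorem~\ref{main} to hold for every abelian variety, and this would give Zhang's inequality for every curve. We have not been able to prove it. Our argument gains a factor $n+1$ from the number of pairs of indices, and loses a factor $(n+1)^{1/4}$ for each of the three determinants. If only real coefficients are available, the points $t_i$ have to lie on a real projective line. The corresponding loss is then of order $n^{1/2}$ for each determinant, which is too large. In codimension $p$ there would be $2p-1$ determinants, so $p\ge3$ also seems to require a further idea.
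\end{remark}

\end{document}
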